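\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}
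\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}

\title{On boundedness of pluricanonical maps in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $m$-th pluricanonical map of a smooth projective variety of general type over a perfect field of characteristic $p>0$ is birational once $m$ exceeds a bound depending only on the dimension and on $p$. The same holds for function fields of general type and, with a bound depending also on the coefficient set, for log canonical pairs with hyperstandard coefficients. Resolution of singularities is not assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

If a smooth projective variety $X$ has maximal Kodaira dimension, then $|mK_X|$ defines a birational map for all large $m$. The boundedness problem for pluricanonical maps asks whether one value of $m$ works for all such $X$ of a given dimension. In characteristic zero the answer is yes, by the theorem of Hacon--McKernan, Takayama and Tsuji \cite{HM06,Tak06,Tsu07}. We prove that the answer is also yes in every positive characteristic and every dimension.

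\begin{theorem}\label{thm:main}
For every integer $n\geq1$ and every prime $p$ there is an integer $m(n,p)$ with the following property. If $X$ is a smooth projective variety of general type and of dimension $n$ over a perfect field of characteristic $p$, then $|mK_X|$ defines a birational map for every $m\geq m(n,p)$.
\end{theorem}

The proofs in characteristic zero rest on resolution of singularities, Nadel vanishing and the extension of pluricanonical forms. In characteristic $p$ the first is not available beyond dimension three, and the other two fail. We begin with some comments.

\begin{remark}
Frobenius methods often require some ordinarity. For example, the subadditivity of Kodaira dimension is proved in \cite{Pat13} over a base of general type, assuming that the Hasse--Witt matrix of the fiber is not nilpotent. Theorem \ref{thm:main} has no hypothesis of this kind, and it covers uniruled varieties of general type. On the other hand, our bound is not effective, and we do not show that it is independent of $p$. We also make no claim about subadditivity itself.
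\end{remark}

\begin{remark}
\emph{Earlier results:} For surfaces the theorem is due to Ekedahl \cite{Eke88}; see \cite{Ale94,HK19} for log surfaces. Y.~Zhang treated varieties whose Albanese map is generically finite and separable \cite{ZhY}. L.~Zhang treated minimal terminal threefolds that are irregular or Gorenstein \cite{ZhL}. A birationality criterion in terms of Frobenius jets is given in \cite{MS14}. In characteristic zero the statements below on pairs and on automorphisms are due to Hacon, McKernan and Xu \cite{HMX13,HMX14}.
\end{remark}

Theorem \ref{thm:main} is a special case of a statement about function fields. Let $K$ be finitely generated over a perfect field $k$. For an integer $l\geq1$ put
\[
\Lambda_l=\Big\{\frac{j}{lr}\ \Big|\ j,r\in\bZ,\ 0\leq j\leq l,\ r\geq1\Big\}.
\]
Given any function $\lambda$ from the set of prime divisors on normal models of $K$ to $\Lambda_l$, set
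\[
R_m(K,\lambda)=\{\eta\in\omega_K^{\otimes m}\mid \ord_E\eta+m\geq m\lambda(E)\text{ for all }E\}.
\]
We call $R_m(K,\lambda)$ \emph{birational} if the ratios of its elements generate $K$, and \emph{generically finite} if $K$ is algebraic over the field they generate. The pair $(K,\lambda)$ is \emph{of general type} if some $R_m(K,\lambda)$ is generically finite. For $\lambda=1$ we recover the canonical ring of a function field \cite{Luo87}, through which the Kodaira dimension is defined in \cite{Pat13}.

\begin{theorem}\label{thm:fields}
There is an integer $m(n,p,l)$ such that if $K/k$ has transcendence degree $n\geq 1$ and characteristic $p$, and $(K,\lambda)$ is of general type with $\lambda$ taking values in $\Lambda_l$, then $R_m(K,\lambda)$ is birational for every $m\geq m(n,p,l)$.
\end{theorem}

\begin{corollary}\label{cor:pairs}
Let $(X,\Delta)$ be a projective log canonical pair of dimension $n$ over a perfect field of characteristic $p$, such that the coefficients of $\Delta$ lie in $1-\Lambda_l$ and $K_X+\Delta$ is big. Then $|\lfloor m(K_X+\Delta)\rfloor|$ defines a birational map for every $m\geq m(n,p,l)$, and
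\[
\vol(K_X+\Delta)\geq m(n,p,l)^{-n}.
\]
\end{corollary}

\begin{corollary}\label{cor:aut}
Let $X$ be as in Theorem \ref{thm:main}, over an algebraically closed field, and let $m=m(n,p,1)$. Then $X$ is birational to a projective variety of degree at most $m^n\vol(K_X)$. Every finite group of birational automorphisms of $X$ of order prime to $p$ has order at most $m^n\vol(K_X)$.
\end{corollary}

The proof uses that the canonical ring is stable under the trace of Frobenius. Suppose that along a sequence of examples the first generically finite degree $t$ tends to infinity. We first find fibrations whose generic fibers are bounded when measured by $tK$, and whose bases are infinitely large on the same scale (Proposition \ref{prop:fibration}). This is an analogue of the fibrations by Seshadri-exceptional subvarieties in \cite{EKL95,HK03}. The canonical class is then big but infinitesimally small along a bounded family of varieties over imperfect fields. We show that this contradicts the integrality of log discrepancies. This last step is modeled on the limit arguments of \cite{HMX13,Bir19} and on the discreteness argument of \cite{Kaw14}.

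In characteristic zero one would now resolve the bounded family. Our substitute is Theorem \ref{thm:polyhedral}: the log discrepancies of a form, together with the orders of finitely many functions, fill out a polyhedral set, uniformly in bounded families. We prove it by fibering over a line and using integrality of slopes, a strategy familiar from \cite{Ked11,Tem13}. Both this theorem and the final contradiction come from Theorem \ref{thm:shilov}, which says that a ring stable under the trace is cut out by valuations of small log discrepancy. Our way of producing sections of bounded degree with the trace goes back to \cite{Kee08,Sch14}; compare \cite[Section 2]{Pat13}.

\subsection{Organization}
Section \ref{sec:stable} is about rings stable under the trace. In Section \ref{sec:families} we apply it to log discrepancies in bounded families. Section \ref{sec:aux} constructs the fibrations mentioned above. Theorem \ref{thm:fields} is proved in Section \ref{sec:argument}, and the other statements of the introduction are deduced in Section \ref{sec:cor}. Appendix \ref{app} compares arbitrary valuations with divisorial ones.

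\subsection{Notation}\label{sec:notation}
The prime $p$ is fixed, and $q$ stands for $p^e$. A \emph{function field} is a finitely generated extension $K$ of a perfect field $k$ of characteristic $p$. Subfields contain $k$. If $\trdeg_kK=n$, then $\omega_K=\bigwedge^n\Omega_K$, and a $p$-basis $x=(x_1,\dots,x_n)$ gives the generator $\dlog x=\bigwedge_jdx_j/x_j$. The trace of Frobenius, or Cartier operator, is
\[
\Tr^e\Big(\sum_{\alpha\in[0,q)^n}g_\alpha^qx^\alpha\dlog x\Big)=g_0\dlog x .
\]
It does not depend on $x$. It extends to $\omega_K^{\otimes(qm+1)}\to\omega_K^{\otimes(m+1)}$ by $\Tr^e(\theta^q\eta)=\theta\Tr^e\eta$. For a subspace $V\subseteq K$ we write $V^{[q]}$ for the set of $q$-th powers, $V^j$ for the span of $j$-fold products, and $\kappa V$ for the span over a subfield $\kappa$.

Valuations are additive, trivial on $k$, and real-valued unless stated otherwise. A valuation \emph{of $K/\kappa$} is one that is trivial on $\kappa$. A valuation is \emph{divisorial} if it is a non-negative rational multiple of some $\ord_E$. This property passes to subfields. We write $\iota(v)$ for the infimum of the positive values of a non-trivial valuation $v$. The \emph{log discrepancy} of $0\neq\omega\in\omega_K$ is
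\[
a_\omega(v)=\sup_x\,v(\omega/\dlog x)\in\bR\cup\{\infty\},
\]
where $x$ runs over all $p$-bases. This is a version of the K\"ahler seminorm of \cite{Tem16} and of the log discrepancy of \cite{Can17}. If $U$ is a variable and $w$ is a valuation of $K(U)$, the definition gives
\begin{equation}\label{eq:restrict}
a_\omega(w|_K)\leq a_{\omega\wedge\dlog U}(w).
\end{equation}

Call $x$ \emph{orthogonal} for $v$ if $v(\sum g_\alpha^px^\alpha)=\min v(g_\alpha^px^\alpha)$ for all sums over $\alpha\in[0,p)^n$. Then the derivations $x_j\partial_j$ do not decrease $v$. Hence $v(\dlog x'/\dlog x)\geq0$ for all $x'$, and $a_\omega(v)=v(\omega/\dlog x)$. This applies when $v$ is monomial in the parameters of a regular local ring, and $x$ consists of these parameters and of lifts of a $p$-basis of the residue field. In particular $a_\omega(\ord_E)=\ord_E\omega+1$, and \eqref{eq:restrict} is an equality for Gauss extensions of divisorial valuations.

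\section{Rings stable under the trace}\label{sec:stable}

\begin{theorem}\label{thm:shilov}
Let $\kappa\subseteq L$ be function fields, $A$ a $\kappa$-subalgebra with fraction field $L$, and $0\neq\Omega\in\omega_L$. Suppose there are $h_0,h,\rho\in L^\times$, an integer $l\geq1$, and integers $n_e\geq0$ with $n_e/q\to\eps$, such that for all $e\gg0$
\[
\rho\cdot\big(\Tr^e(h_0h^{n_e}a\,\Omega)/\Omega\big)^l\in A\qquad\text{for every }a\in A.
\]
Let $f\in L$ and let $\Sigma\subseteq A$ be finite. Then at least one of the following holds.
\begin{enumerate}
\item There are $0\neq g\in A$ and integers $0\leq m_j=o(j)$ such that $g^{m_j}f^i\in A$ for all $0\leq i\leq j$.
\item There is a valuation $w$ of $L/\kappa$, non-negative on $\Sigma$, such that $w(f)<0$ and
\[
a_\Omega(w)\leq\iota(w)+w(\rho)/l+\eps\,w(h).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a finitely generated $\kappa$-subalgebra $B_0\subseteq A$ containing $\Sigma$, with fraction field $L$. Choose $0\neq g\in B_0$ such that $B=B_0[1/g]$ is regular, contains $f$, contains $h_0,h,\rho$ as units, and has $\Omega$ as a generator of its top forms. Then $\Tr^e(B\Omega)\subseteq B\Omega$, so we may replace $A$ by $A\cap B$. Now $B=A[1/g]$, and we may assume $A\neq B$.

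Put $\nu(b)=\sup\{j\in\bZ\mid b\in g^jA\}$. Let $W$ be the space of semivaluations $w:B\to\bR\cup\{\infty\}$ with $w\geq0$ on $A$ and $w(g)=1$. By \cite[Theorems 1.2.1 and 1.3.1]{Ber90}, $W$ is compact and
\begin{equation}\label{eq:spectral}
\min_{w\in W}w(b)=\lim_{j}\nu(b^j)/j\qquad(b\in B).
\end{equation}
If $w(f)\geq0$ on $W$, this gives (1). Otherwise use Zorn's lemma to choose a minimal closed subset $W'\subseteq W$ on which all the minima \eqref{eq:spectral} are attained. Pick $w\in W'$ with $w(f)<0$. Let $\fp=w^{-1}(\infty)$ and $n=\trdeg_kL$.

\emph{Claim. If $x_1,\dots,x_n\in B\setminus\fp$ is a $p$-basis of $B_\fp$ and $b=\Omega/\dlog x$, then}
\begin{equation}\label{eq:claim}
w(b)\leq\sum_j|w(x_j)|+w(\rho)/l+\eps\,w(h).
\end{equation}

Fix $\delta>0$. Choose $c\in B\setminus\fp$ such that $x$ is a $p$-basis of $B[1/c]$ consisting of units. Let $N$ be an open neighborhood of $w$ in $W'$ on which $c$ has finite value, and on which the values of $x_j,b,\rho,h$ are within $\delta$ of their values at $w$. By minimality of $W'$, some $y_0\in B$ has a finite minimum on $W'$ that is attained only in $N$, say at $w_1$. Put $\tau=\sum_j\max(0,-w(x_j))+n\delta$, and let $r>1/\delta$ be a power of $p$. Take $y=y_0^ag^{a'}$, where $a\gg0$ and $a'\in\bZ$ is chosen so that $r\tau<w_1(y)\leq r\tau+1$.

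For every $I\subseteq\{1,\dots,n\}$, the element $y_I=y\prod_{j\in I}x_j^r$ is strictly positive on $W'$. On $N$ this follows from the choice of $\tau$, and outside $N$ from $a\gg0$. By \eqref{eq:spectral}, $\nu(y_I^j)$ grows at least linearly in $j$. For $\alpha\in[0,q)^n$, the element $y^{q/r}x^\alpha$ is a product of $q/r$ of the $y_I$ and a monomial in $x$ with exponents less than $r$. So for $e\gg0$ all these elements lie in $A$.

Write $z=h_0h^{n_e}y^{q/r}b=\sum_{\alpha\in[0,q)^n}z_\alpha^qx^{-\alpha}$ with $z_\alpha\in B[1/c]$. The hypothesis, applied to $y^{q/r}x^\alpha$, says that $\rho(z_\alpha/b)^l\in A$. Some $\alpha$ satisfies $q\,w_1(z_\alpha)\leq w_1(z)+w_1(x^\alpha)$. Therefore
\[
w_1(b)\leq w_1(\rho)/l+w_1(z)/q+\sum_j\max(0,w_1(x_j)).
\]
As $e\to\infty$, $w_1(z)/q$ tends to $\eps w_1(h)+w_1(y)/r\leq\eps w_1(h)+\tau+\delta$. Letting $\delta\to0$ proves the claim.

Suppose $\fp\neq0$. Then $B_\fp$ has a $p$-basis $z_1,x_2,\dots,x_n\in B$ with $z_1\in\fp$ and $x_j\notin\fp$. Take $x_1=1+z_1g^{-pM}$. The left side of \eqref{eq:claim} is then $pM$ plus a constant, while the right side does not depend on $M$. This is absurd, so $w$ is a valuation of $L/\kappa$.

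Finally, let $x$ be any $p$-basis of $L$. Multiplying the $x_j$ by $p$-th powers, and making monomial substitutions that are invertible modulo $p$, changes $\dlog x$ only by a factor in $\mathbb{F}_p^\times$. The monoid $w(B\setminus0)$ contains $\bZ$ and generates $w(L^\times)$. So it equals $w(L^\times)$ if $\iota(w)>0$, and it is dense in $\bR$ otherwise. Hence by such changes we can arrange that $x_j\in B$ and $\sum_j|w(x_j)|\leq\iota(w)+\delta$, for any $\delta>0$. Now \eqref{eq:claim} gives (2).
\end{proof}

\begin{definition}
Let $\kappa\subseteq K$ be function fields, $d=\trdeg_\kappa K$, and $0\neq\omega\in\omega_K$. A \emph{filtration} of $K/\kappa$ is an increasing sequence of $\kappa$-subspaces $S_m\subseteq K$, $m\geq0$, such that $1\in S_0$, $S_mS_{m'}\subseteq S_{m+m'}$, and $S=\bigcup S_m$ has fraction field $K$. We set $\vol(S)=\limsup_m\dim_\kappa S_m/m^d$. Let $c\geq1$ be an integer.
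\begin{enumerate}
\item $S$ is \emph{$c$-stable} if $\Tr^e(S_{qm}\omega)\subseteq S_{m+c}\omega$ for all $e$ and $m$.
\item $S$ is \emph{almost $c$-stable} if there are $0\neq h\in S$ and $0\leq n_e=o(q)$ such that, for $e\gg0$, $\Tr^e(h^{n_e}S_{qm}\omega)\subseteq S_{m+c}\omega$ for all $m$.
\item $z\in K^\times$ is \emph{$c$-sharp over $\kappa$} if $a_\omega(u)\geq-u(z)/c$ for every divisorial valuation $u$ of $K/\kappa$ with $u(z)<0$.
\end{enumerate}
Sharpness depends only on the algebraic closure of $\kappa$ in $K$. It is unaffected by multiplying $z$ by a non-zero element of that closure.
\end{definition}

\begin{example}\label{ex:regular}
Let $S=\kappa[g_1,\dots,g_N]$ be filtered by degree, and suppose that $\Tr(S\omega)\subseteq S\omega$. This holds if $S$ is regular and $\omega$ generates its top forms. Let $\tau$ be a $p$-basis of $\kappa$. If $c_0$ bounds the degrees of the elements $\Tr(\tau^\beta g^\alpha\omega)/\omega$ with all exponents in $[0,p)$, then $\Tr(S_m\omega)\subseteq S_{\lfloor m/p\rfloor+c_0}\omega$. Iterating, $S$ is $2c_0$-stable.
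\end{example}

\begin{proposition}\label{prop:sharp}
Let $S$ be an almost $c$-stable filtration of $K/\kappa$. Let $z_1,\dots,z_s\in S$ and $\kappa_j=\kappa(z_1,\dots,z_j)$, and assume that $K/\kappa_s$ is algebraic. Suppose that each $z_j$ either lies in $S_c$ or is $c$-sharp over $\kappa_{j-1}$. Then there is a constant $C=C(c,s)$ such that
\begin{enumerate}
\item $S_C$ contains a transcendence basis of $K/\kappa$, and
\item for $0\leq j\leq s$, the algebraic closure of $\kappa_j$ in $K$ has degree at most $C\vol(S)$ over $\kappa_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $s$. If $s=0$, then $\vol(S)=[K:\kappa]$. Let $s>0$, $z=z_1$, $M=c(c+1)$ and $c_1=M+1$. We first find $0\neq g\in S$ and $m_j=o(j)$ with
\begin{equation}\label{eq:almostdegree}
g^{m_j}z^i\in S_{c_1j}\qquad(0\leq i\leq j,\ j\gg0).
\end{equation}
This is clear if $z\in S_c$. Otherwise apply Theorem \ref{thm:shilov} to
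\[
A=\bigoplus_mS_mU^m,\quad\Omega=\omega\wedge\dlog U,\quad\rho=U^c,\quad l=1,\quad\eps=0,\quad f=zU^M,
\]
and $\Sigma=\{U,zU^{M'}\}$, where $z\in S_{M'}$. In case (2) we have $w(z)<-Mw(U)$ and $w(z)\geq-M'w(U)$, so $w(U)>0$ and $\iota(w)\leq w(U)$. By \eqref{eq:restrict}, $a_\omega(w|_K)\leq(c+1)w(U)<-w(z)/c$. By Proposition \ref{prop:density} this contradicts sharpness. So we are in case (1), and taking the leading coefficient in $U$ gives \eqref{eq:almostdegree}.

Since $\kappa_1=\sum_{i<q}\kappa_1^q\kappa z^i$, \eqref{eq:almostdegree} shows that $\kappa_1S$ is almost $(c+c_1+1)$-stable, with multiplier $(hg)^{\max(n_e,m_q)}$. If $z$ is transcendental over $\kappa$, it also shows that $m\dim_{\kappa_1}\kappa_1S_m\leq\dim_\kappa S_{(c_1+1)m}$ for $m\gg0$. In any case $\vol(\kappa_1S)\leq(c_1+1)^d\vol(S)$. By induction (2) holds for $j\geq1$, and some $S_{C'}$, with $C'$ bounded, contains a transcendence basis of $K/\kappa_1$. Adding $z$ if it is transcendental, we get a transcendence basis $x$ of $K/\kappa$ and a bounded $c_2$ with
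\[
g^{m_j}x^\alpha\in S_{c_2j}\qquad(\alpha\in[0,j]^d,\ j\gg0).
\]

Let $b_1,\dots,b_N\in S$ be a basis of $K/\kappa(x)$. Counting the elements $g^{m_j}x^\alpha b_i$ gives $N\leq c_2^d\vol(S)$, which proves (2) for $j=0$. The sets $\kappa x^\alpha b_i$ with $\alpha\in[0,q)^d$ span $K$ over $K^q$. So one of them contains an element $y$ with $y'=\Tr^e(h^{n_e}g^{m_{2q}}y\omega)/\omega\neq0$. For $e\gg0$, almost stability applied to $y$ and to $x_j^qy$ shows that $y'$ and all $x_jy'$ lie in $S_{2c_2+1+c}$. The field generated by this space therefore contains $x$, which proves (1).
\end{proof}

\section{Behavior of log discrepancies in bounded families}\label{sec:families}

It is convenient to express boundedness with ultraproducts.

\begin{notation}\label{not:bounded}
Fix a non-principal ultrafilter on $\bN$. The words ``almost all $i$'' and limits in $i$ refer to it, and $\prod^*$ denotes the ultraproduct. Let $\kappa_i\subseteq K_i$ be function fields over perfect fields $k_i$, with $\trdeg_{k_i}K_i$ and $d=\trdeg_{\kappa_i}K_i$ fixed. A \emph{bounded model} is a sequence of algebras $B_i=\kappa_i[X_1,\dots,X_N]/I_i$ with fraction field $K_i$, where $N$ is fixed and the $I_i$ are generated in bounded degree. Given a bounded model, the sequences of quotients of polynomials of bounded degree form a subfield $K^\flat\subseteq\prod^*K_i$. It is finitely generated of transcendence degree $d$ over $\kappa^*=\prod^*\kappa_i$. Its elements are called \emph{bounded}.

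A variety over $\kappa^*$, with finitely many functions, divisors and morphisms, gives the same data over $\kappa_i$ for almost all $i$. By \cite{vdDS84}, the map $\kappa^*[X]\to\prod^*\kappa_i[X]$ is faithfully flat, and prime ideals extend to prime ideals. So non-emptiness, integrality, dimension and Hilbert polynomials are preserved, and hence so are intersection numbers. A $p$-basis $x$ of $K^\flat$ is a $p$-basis of $K_i$ for almost all $i$: it has the right cardinality, and finitely many identities show that it generates $K_i$ over $K_i^p$. The forms $b\dlog x$ with $b\in K^\flat$ are also called bounded.
\end{notation}

We use one known case of local uniformization \cite{Cut22}. Let $u$ be an Abhyankar valuation, of any rank, on a finitely generated extension of any field. Then $u$ dominates a regular local ring of a model, whose parameters have $\bQ$-linearly independent values, and in which any prescribed finite set of non-zero elements consists of units times Laurent monomials.

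\begin{lemma}\label{lem:chart}
In the situation of Notation \ref{not:bounded}, let $g_1,\dots,g_r$ and $\omega$ be bounded and non-zero. Let $u_i$ be divisorial valuations of $K_i/\kappa_i$. Assume that there are $d$ bounded functions whose initial forms for $u_i$ are algebraically independent over $\kappa_i$. Then there are an integer $r\times s$ matrix $M$ and a vector $a\in\bZ^s$ such that for almost all $i$:
\begin{enumerate}
\item there is $\mu_i\in\bQ_{\geq0}^s$ with $u_i(g)=M\mu_i$ and $a_\omega(u_i)\geq a\cdot\mu_i$;
\item for each $\mu\in\bQ^s_{\geq0}$ there is a divisorial valuation $u_\mu$ of $K_i/\kappa_i$ with $u_\mu(g)=M\mu$ and $a_\omega(u_\mu)=a\cdot\mu$;
\item if the first two rows of $M$ are independent, the initial forms of $g_1,g_2$ for $u_\mu$ are algebraically independent over $\kappa_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $u_i$ define a valuation $u$ of $K^\flat/\kappa^*$ with values in $\prod^*\bQ$. It is monomial in the $d$ given functions, so it is Abhyankar. Uniformize it, and let $x'$ be the resulting orthogonal $p$-basis. Uniformize it again so that $g$, $x'$ and $\omega/\dlog x'$ become monomial, with parameters $z_1,\dots,z_s$ and $p$-basis $x=(z,y)$. The ratio $\dlog x'/\dlog x$ lies in the new local ring. It has value zero since both bases are orthogonal. So $\omega/\dlog x$ is monomial too. Let $M$ and $a$ be the exponents of $g$ and of $\omega/\dlog x$.

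Spread out to an affine algebra that has $x$ as a $p$-basis, and in which $y$ and the units involved are invertible. For almost all $i$ the corresponding $\kappa_i$-algebra has the same properties, $u_i$ is non-negative on it, and the $z_j$ have a common zero. Taking $\mu_i=u_i(z)$ gives (1). The algebra is regular because it has a $p$-basis, and $z$ is a regular system of parameters at a generic point of $\{z=0\}$. The monomial valuations there satisfy (2). They satisfy (3) because distinct monomials in $g_1,g_2$ have distinct exponents in $z$.
\end{proof}

\begin{notation}[Initial forms]\label{not:initial}
Let $u$ be a non-trivial divisorial valuation of $K$. Extend it to the Gauss valuation of $K(U)$ with $u(U)=\iota(u)$, and let $\overline K$ be the residue field. The initial form $\bar f$ of $f\neq0$ is the residue of $fU^{-u(f)/\iota(u)}$. Thus $\overline K$ is the fraction field of the graded ring of $u$. The initial forms of a subfield $K_0$ generate a subfield $\overline{K_0}$, with $\trdeg_k\overline{K_0}=\trdeg_kK_0$. Let $\bar\omega\in\omega_{\overline K}$ be the Poincar\'e residue of $U^{-a_\omega(u)/\iota(u)}\omega\wedge\dlog U$.

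If $R$ is a filtration of $K/K_0$, let $\overline R_m$ be the $\overline{K_0}$-span of the initial forms of $R_m$. This is a filtration of $\overline K/\overline{K_0}$ with $\vol(\overline R)\leq\vol(R)$. \emph{If $R$ is $c$-stable for $\omega$, then $\overline R$ is $c$-stable for $\bar\omega$.} Indeed, let $x$ consist of a uniformizer of $u$ on $K$ and lifts of a $p$-basis of its residue field, and write $\omega=b\dlog x$. Then $\bar x$ is a $p$-basis of $\overline K$ and $\bar\omega=\pm\bar b\dlog\bar x$. Expanding $fb=\sum g_\alpha^qx^\alpha$ shows that $\Tr^e(\bar f\bar\omega)/\bar\omega$ is either zero or the initial form of $\Tr^e(f\omega)/\omega$. It remains to note that the initial forms of $K_0$ span $\overline{K_0}$ over its $q$-th powers.
\end{notation}

\begin{lemma}\label{lem:direction}
In Notation \ref{not:initial}, assume that $u|_{K_0}$ is non-trivial. Let $F$ be a divisorial valuation of $\overline K/\overline{K_0}$ and let $g_1,\dots,g_r\in K^\times$. For small rational $s>0$ there is a divisorial valuation $u_s$ of $K$ extending $u|_{K_0}$, with
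\[
u_s(g_j)=u(g_j)+sF(\bar g_j),\qquad a_\omega(u_s)\leq a_\omega(u)+s\,a_{\bar\omega}(F).
\]
If $F(\bar g_j)\neq0$, the initial form of $g_j$ for $u_s$ is transcendental over $\overline{K_0}$.
\end{lemma}

\begin{proof}
We may assume that $F$ has value group $\bZ$. Take a normal projective model of $K(U)$ on which $u$ is a divisor and the center of $F$ has codimension two, and which dominates a model of $K_0(U)$ on which $u$ is a divisor. Localize at the center of $F$ and apply resolution for excellent surfaces \cite{Lip78}. We get a regular local ring with parameters $z_1,z_2$ such that $u=\iota(u)\ord_{z_1}$ and $F=\ord_{\bar z_2}$.

Let $u_s$ be the monomial valuation with weights $u(z_j)+sF(\bar z_j)$. Any fixed $g\in K(U)^\times$ has, for small $s$, a monomial initial form and value $u(g)+sF(\bar g)$. Write $\omega\wedge\dlog U=b\dlog(z_1,z_2,y)$, where $y$ lifts a $p$-basis of the residue field. Then $u(b)=a_\omega(u)$ and $F(\bar b)=a_{\bar\omega}(F)$, so \eqref{eq:restrict} gives the inequality. The local ring dominates the valuation ring of $u$ in $K_0(U)$, and $u_s(U)=u(U)$. So $u_s=u$ on $K_0$. Finally, let $t\in K_0$ have $u(t)>0$. If $F(\bar g_j)\neq0$, then the initial monomials of $t$ and $g_j$ have independent exponents.
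\end{proof}

We recall MacLane's description of valuations on a line \cite{Mac36}, \cite[Chapter 4]{Rut14}. Let $v_0$ be a valuation of $K_0$ with value group $\bZ$. Every extension $w$ of $v_0$ to $K_0(x)$ with $w(x)\geq0$ and transcendental residue extension arises from the Gauss valuation $w_G$ by finitely many augmentations. If $w\neq w_G$, let $w'$ be its predecessor. There is then a monic $Q\in K_0[x]$, irreducible over the completion $\widehat K_0$, such that $w$ belongs to the family
\begin{equation}\label{eq:maclane}
w_\gamma\Big(\sum_ia_iQ^i\Big)=\min_i\big(w'(a_i)+i\gamma\big)\qquad(\deg a_i<\deg Q,\ \gamma\in\bQ,\ \gamma\geq\gamma_0:=w'(Q)).
\end{equation}
We have $w_{\gamma_0}=w'$, and $w_\gamma$ is the only extension of $v_0$ for which $Q$ has value $\gamma$ and $\bar Q$ is transcendental over $\overline{K_0}$. For $\gamma>\gamma_0$ the value group of $w_\gamma$ is $\Gamma+\bZ\gamma$, where $\Gamma$ is the value group of $\widehat K_0[x]/(Q)$. For such $\gamma$ the initial forms of the polynomials of degree less than $\deg Q$ span a field of degree $\deg Q$ over $\overline{K_0}$.

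\begin{proposition}\label{prop:minimum}
Let $K_0\subseteq K$ be function fields, $d=\trdeg_{K_0}K$, and $v_0$ a divisorial valuation of $K_0$ with value group $\bZ$. Let $R=K_0[g_1,\dots,g_N]$ have fraction field $K$, and filter it by degree. Assume that $R$ is $c$-stable for $\omega$, that $\vol(R)\leq c$, and that $N\leq c$. Let $V$ be the set of divisorial valuations $u$ of $K$ extending $v_0$ with all $u(g_j)\geq0$. Assume that $V\neq\emptyset$ and that $a_\omega$ is bounded below on $V$.

Then $a_\omega$ attains its minimum on $V$ at a valuation $u$ with the following properties, for an integer $b=b(c,d)$.
\begin{enumerate}
\item The index $[u(K^\times):\bZ]$ divides $b$.
\item Let $\kappa_u=\overline{K_0}(\bar g_j\mid u(g_j)=0)$. There are $Q_1,\dots,Q_d\in R$ such that $\overline K$ is algebraic over $\overline{K_0}(\bar Q_1,\dots,\bar Q_d)$, and each $\bar Q_j$ is $b$-sharp for $\bar\omega$ over $\kappa_u(\bar Q_1,\dots,\bar Q_{j-1})$.
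\end{enumerate}
\end{proposition}

\begin{proof}
If $d=0$, then $V$ is finite and $[K:K_0]\leq c$. Let $d>0$. We may assume that $x=g_1$ is transcendental over $K_0$. Put $K_1=K_0(x)$. As in the proof of Proposition \ref{prop:sharp}, $K_1R$ is $(c+1)$-stable, with volume at most $2^dc$.

For a divisorial extension $w$ of $v_0$ to $K_1$, let $\psi(w)$ be the infimum of $a_\omega$ over the elements of $V$ extending $w$. If $\psi(w)<\infty$, then by induction it is attained at a valuation $u_w$ satisfying (1) and (2) over $K_1$, with a constant $b_1$ and elements $Q_2,\dots,Q_d$. Clearing denominators, we may take $Q_j\in R$. In particular
\begin{equation}\label{eq:integral}
b_1\psi(w)\in w(K_1^\times).
\end{equation}
Fix a family \eqref{eq:maclane} on which $\psi$ is not identically $\infty$, and write $\psi(\gamma)=\psi(w_\gamma)$.

\emph{Step 1: $\psi(\gamma)$ is the minimum of finitely many pieces.} Here a \emph{piece} is a function that is affine with rational coefficients on a closed rational interval (possibly a point or unbounded), and is $\infty$ elsewhere.

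Enumerate the pieces that are $\geq\psi$. If the assertion fails, choose $\gamma_i$ with $\psi(\gamma_i)<\infty$ at which none of the first $i$ pieces equals $\psi$. Each number occurs only finitely often among the $\gamma_i$. Let $u_i=u_{w_{\gamma_i}}$.

Choose a subfield $\kappa\subseteq K_0$ on which $v_0$ is trivial, with $\trdeg_\kappa K_0=1$. By Riemann--Roch there is $t\in K_0$ whose only zero on the curve $K_0/\kappa$ is $v_0$. Choose a finitely generated regular $\kappa$-algebra $R'\subseteq K$ containing $t$, $Q$, the $g_j$ and generators of $K_0$, whose top forms are generated by $\omega$. It is stable by Example \ref{ex:regular}. After multiplication by elements of $K_0$, the elements $Q_2,\dots,Q_d$ attached to $u_i$ lie in $R'$. Apply Proposition \ref{prop:sharp} to $\overline{R'}$ and the list $\bar t,\bar Q,\bar g_1,\dots,\bar g_N,\bar Q_2,\dots,\bar Q_d$. We get $C$, independent of $i$, such that $R'_C$ contains $d+1$ elements whose initial forms for $u_i$ are algebraically independent over $\kappa$.

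So Lemma \ref{lem:chart} applies to the constant sequence $K/\kappa$ and the functions $t,Q,g_1,\dots,g_N$. The rows of $t$ and $Q$ are independent, since $\gamma_i$ is not constant. Each $u_\mu$ with $u_\mu(t)=v_0(t)$, $u_\mu(Q)=\gamma\geq\gamma_0$ and $u_\mu(g_j)\geq0$ therefore lies in $V$ and extends $w_\gamma$. The minimum of $a\cdot\mu$ under these linear conditions is thus a minimum of finitely many pieces that are $\geq\psi$. It equals $\psi$ at almost all $\gamma_i$. This is a contradiction.

\emph{Step 2: slopes.} By Step 1, $\psi$ has a smallest minimizer $\gamma$. Suppose that $\gamma>\gamma_0$. Let $\alpha_\pm\in[0,\infty]$ be the limit of $(\psi(\gamma\pm s)-\psi(\gamma))/s$ as $s\searrow0$. Then $\alpha_->0$.

If $\psi(\gamma')=\alpha\gamma'+\beta$ on an interval, then \eqref{eq:integral} gives $b_1\alpha\in\bZ$ and $b_1\beta\in\Gamma$, because the primitive vectors of an open cone generate $\bZ^2$. Let $r$ be the order of $\gamma$ modulo $\Gamma$. If both $\alpha_\pm$ are finite, it follows that $r$ divides $b_1(\alpha_-+\alpha_+)$. In all cases
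\begin{equation}\label{eq:slopes}
\alpha_-\geq1/b_1,\qquad\max(\alpha_-,\alpha_+)\geq r/(2b_1).
\end{equation}
Let $u=u_{w_\gamma}$, and let $F$ be a divisorial valuation of $\overline K/\kappa_u$ with $F(\bar Q)\neq0$. The valuation $u_s$ of Lemma \ref{lem:direction} lies in $V$ and extends $w_{\gamma+sF(\bar Q)}$. So $a_{\bar\omega}(F)\geq\alpha_\pm|F(\bar Q)|$, where the sign is that of $F(\bar Q)$. By \eqref{eq:slopes}, $\bar Q$ is $b_1$-sharp over $\kappa_u$, and one of $\bar Q^{\pm r}$ is $2b_1$-sharp over $\kappa_u$. In particular $u$ satisfies (2) with $Q_1=Q$.

\emph{Step 3: the index.} Apply Proposition \ref{prop:sharp} to $\overline R$ and the list formed by the $\bar g_j$ with $u(g_j)=0$, followed by $\bar Q,\bar Q_2,\dots,\bar Q_d$. It bounds the degree of the algebraic closure of $\overline{K_0}$ in $\overline K$. So $\deg Q$ is bounded in terms of $c$ and $d$.

The filtration $R^\sharp_m=Q^{-m}R_{(\deg Q+1)m}$ of $R[1/Q]$ is $c$-stable, and its volume is now bounded. Apply the proposition to $\overline{R^\sharp}$, with $\bar Q$ replaced by the sharp element $\bar Q^{\pm r}$. It bounds the degree of $\bar Q$ over $\kappa_u(\bar Q^r)$. This degree is $r$, because that field is generated by initial forms with values in $\Gamma$. Hence $[u(K^\times):\bZ]\leq b_1r\deg Q$ is bounded.

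\emph{Conclusion.} Start with any element of $V$, and let $w$ be its restriction to $K_1$. If $w\neq w_G$, minimize $\psi$ on the family \eqref{eq:maclane} through $w$. If the smallest minimizer is $\gamma_0$, replace $w$ by $w'$ and repeat. We end either in the situation of Step 2 or at $w_G$. In the latter case $u_{w_G}$ satisfies (1), and it satisfies (2) with $Q_1=x$, since $\bar x\in\kappa_u$. So every element of $V$ can be replaced, without increasing $a_\omega$, by one satisfying (1) and (2). On these, $a_\omega$ is bounded below and takes values in $\frac1b\bZ$. So it attains its minimum.
\end{proof}

\begin{theorem}\label{thm:polyhedral}
In the situation of Notation \ref{not:bounded}, let $g_1,\dots,g_r$ and $\omega$ be bounded and non-zero. Then the set
\[
\Sigma_i=\{(u(g_1),\dots,u(g_r),a)\in\bQ^{r+1}\mid u\text{ a divisorial valuation of }K_i/\kappa_i,\ a\geq a_\omega(u)\}
\]
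is, for almost all $i$, one and the same finite union of rational polyhedral cones.
\end{theorem}

\begin{proof}
We may add functions to the list. So we may assume that $B_i=\kappa_i[g_1^{\pm1},\dots,g_r^{\pm1}]$ has fraction field $K_i$, has a $p$-basis $x$ among the $g_j$, and that $\omega/\dlog x$ is one of the $g_j$. By Example \ref{ex:regular}, $B_i$ is $c$-stable, with volume at most $c$, for some $c$ independent of $i$. For a variable $t$, the filtrations $\kappa_i(t)B_i$ and $B_i[t]$ are then uniformly stable for $\omega'=\omega\wedge\dlog t$.

Take any points of $\Sigma_i$, given by valuations $u_i$. After scaling, $\gamma_{ij}=u_i(g_j)$ are integers. Apply Proposition \ref{prop:minimum} to $K_i(t)/\kappa_i(t)$, $v_0=\ord_t$, the form $\omega'$, and the generators $(g_jt^{-\gamma_{ij}})^{\pm1}$. The set $V$ contains the Gauss extension of $u_i$. On $V$ the value of $\omega/\dlog x$ is constant, and it bounds $a_{\omega'}$ from below. We obtain $u_i'$ with $u_i'(g)=u_i(g)$ and $a_{\omega'}(u'_i)\leq a_\omega(u_i)$, and elements $Q_j$, which we may take in $B_i[t]$.

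Apply Proposition \ref{prop:sharp} to $\overline{B_i[t]}$ and the list $\bar t,\bar g_1,\dots,\bar g_r,\bar Q_1,\dots,\bar Q_d$. It shows that Lemma \ref{lem:chart} applies to $K_i(t)/\kappa_i$ and $u'_i$. For almost all $i$, the fixed cone $\{(M\mu,a')\mid\mu\geq0,\ a'\geq a\cdot\mu\}$ contains the given point, and by \eqref{eq:restrict} it is contained in $\Sigma_i$.

Now enumerate the rational polyhedral cones $\sigma_1,\sigma_2,\dots$ that are contained in $\Sigma_i$ for almost all $i$. If the theorem failed, we could choose points of $\Sigma_i\setminus(\sigma_1\cup\dots\cup\sigma_{j(i)})$ with $j(i)\to\infty$. This contradicts what we have just proved.
\end{proof}

\section{Auxiliary lemmas}\label{sec:aux}

Let $S$ be a $c$-stable filtration of $K/\kappa$ such that $S_1$ generates $K$ over $k$. Let $n=\trdeg_kK$. Choose a $p$-basis $x\subseteq S_1$, write $\omega=b\dlog x$, and put $m_0=n+c+1$. For $f\in S_q$ we have $fb=\sum_\alpha(f_\alpha b)^qx^{-\alpha}$, where $f_\alpha=\Tr^e(fx^\alpha\omega)/\omega\in S_{m_0}$. Hence
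\begin{equation}\label{eq:expand}
S_q\subseteq b^{q-1}\sum_{\alpha\in[0,q)^n}S_{m_0}^{[q]}\,x^{-\alpha}.
\end{equation}
The right side is a vector space over $\kappa^q$, and $[\kappa:\kappa^q]=q^{n-d}$. So $\dim_\kappa S_q\leq q^d\dim_\kappa S_{m_0}$.

\begin{lemma}\label{lem:model}
Let $S_i$ be filtrations of $K_i/\kappa_i$ as above, with $n$, $d$, $c$ fixed and $\dim_{\kappa_i}S_{i,m_0}$ bounded. Then $K_i/\kappa_i$ has a bounded model for which the forms $\omega_i$ are bounded, and for which $S_{i,m}$ consists of polynomials of degree at most $Cm$, for a fixed $C$ and all $m\geq1$.
\end{lemma}

\begin{proof}
Let $B_i$ be generated by a basis of $S_{i,m_0}$, the $x_j^{\pm1}$ and $b$. The degree bound follows from \eqref{eq:expand}. These generators give a subalgebra $\kappa^*[X]/I$ of $\prod^*K_i$. By \eqref{eq:expand} applied to $1\in S_p$, the element $b^{p-1}$ lies in the field generated by the others. So the growth estimate above shows that this subalgebra has dimension at most $d$. For almost all $i$, the corresponding $\kappa_i$-algebra is a domain of dimension at most $d$ that surjects onto $B_i$. It is therefore equal to $B_i$.
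\end{proof}

\begin{proposition}\label{prop:fibration}
Let $S_i$ be $c$-stable filtrations of $K_i/k_i$ such that $S_{i,1}$ generates $K_i$, with $c$ and $n=\trdeg_{k_i}K_i$ fixed. Then there are an integer $m_1$, subspaces $1\in W_i\subseteq K_i$, and $h_i\neq0$ with $h_iW_i\subseteq S_{i,m_1}$, such that the fields $\kappa_i=k_i(W_i)$ have the following properties.
\begin{enumerate}
\item The conclusion of Lemma \ref{lem:model} holds for $K_i/\kappa_i$ and $\kappa_iS_i$.
\item For every $\eps>0$ and almost all $i$, the space $W_i^{\lceil\eps q\rceil}$ spans $\kappa_i$ over $\kappa_i^q$ for all $e\gg0$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof, symbols without the index $i$ denote ultraproducts. Let $\sK\subseteq K$ be the field generated by the $S_m$, $m\in\bN$. Call a subset $V\subseteq\sK$ \emph{small} if $hV\subseteq S_m$ for some $m$ and some $0\neq h\in S_m$. Finite sets are small, and so are sums and products of small sets. By \eqref{eq:expand}, $b^{p-1}\in\sK^p(x)$ and $x$ is a $p$-basis of $\sK$. A Hasse derivative with respect to $x$ is $K^q$-linear for large $q$. So, by \eqref{eq:expand} again, it maps $S_{m_0}$ to a small set.

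Let $\bL\supseteq K$ be algebraically closed, let $\sO=\bL\otimes_k\sK$, and let $\fm$ be the kernel of the multiplication $\sO\to\bL$. Call a prime $\fp\subseteq\fm$ \emph{short} if $\bL\otimes S_{m_0}$ has finite-dimensional image in $\sO/\fp$. For instance, $\fm$ is short. If $\fp$ is short, then by \eqref{eq:expand} the image of $\bL\otimes S_m$ has dimension $O(m^n)$, and $\sO/\fp$ is a localization of a finitely generated $\bL$-algebra. So $\sO/\fp$ is Noetherian of transcendence degree at most $n$, and every small set spans a finite-dimensional subspace of it.

By Krull's intersection theorem, the image of $\bL\otimes S_{m_0}$ injects into $\sO/(\fp+\fm^j)$ for some $j$. The map $\sO\to\sO/\fm^j$ is truncated Taylor expansion. Hence, if $f_1,\dots,f_N\in S_{m_0}$ give a basis of that image, then
\begin{equation}\label{eq:coeff}
1\otimes f\equiv\sum_\nu D_\nu(f)\otimes f_\nu\pmod\fp\qquad(f\in S_{m_0}),
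\end{equation}
where each $D_\nu$ is a finite $\bL$-linear combination of Hasse derivatives.

\emph{Step 1: there is a smallest short prime.} Choose a short $\fp$ with $\trdeg_\bL\sO/\fp$ maximal, and let $\fp'$ be any short prime. Embed $\sO/\fp$ in a large algebraically closed field $\bL'$. Let $\phi:\bL\to\bL'$ be the structure map, and let $\chi:\bL\to\bL'$ extend the map $\sK\to\sO/\fp$ given by the second factor. Write $\phi\fp$ and $\chi\fp'$ for the extensions of these ideals to $\bL'\otimes_k\sK$ along $\phi$ and $\chi$. They are prime since $\bL$ is algebraically closed.

Let $\fq$ be the preimage of $\chi\fp'$ under $\phi\otimes1$. The preimage of $\chi\fm$ is $\fp$, so $\fq\subseteq\fp$. Modulo $\chi\fp'$ we have $1\otimes f\equiv\sum\chi(D'_\nu f)\otimes f'_\nu$, where $D'_\nu$ and $f'_\nu$ belong to $\fp'$. As $f$ runs through $S_{m_0}$, its Hasse derivatives run through small sets. Since $\fp$ is short, the elements $\chi(D'_\nu f)$ span a finite-dimensional space over $\phi(\bL)$. Thus $\fq$ is short, and $\fq=\fp$ by maximality. This means that $\phi\fp\subseteq\chi\fp'$.

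Taking $\fp'=\fp$ and comparing transcendence degrees gives $\phi\fp=\chi\fp$. For general $\fp'$ we then get $\chi\fp\subseteq\chi\fp'$, so $\fp\subseteq\fp'$.

\emph{Step 2: construction of $W$.} By Step 1, $\fp$ is invariant under $\Aut(\bL/\sK)$. So the $D_\nu(f)$ lie in the perfect closure of $\sK$. Projecting $\bL$ linearly onto this perfect closure, we may assume that the coefficients of the $D_\nu$ lie in $\sK^{1/q_0}$, for some power $q_0$ of $p$. Then
\[
W=k+\sum_\nu D_\nu(S_{m_0})^{[q_0]}
\]
is small, and it is the ultraproduct of subspaces $W_i$ defined by the same formula. This gives $h_i$ and $m_1$. The equality $\phi\fp=\chi\fp$ implies that $\phi(D_\nu f)=\chi(D_\nu f)$. Therefore
\begin{equation}\label{eq:constant}
a\otimes1-1\otimes a\in\fp\qquad(a\in W).
\end{equation}
Reducing \eqref{eq:coeff} modulo $\fm$ gives
\begin{equation}\label{eq:span}
S_{m_0}^{[q_0]}\subseteq\sum_\nu Wf_\nu^{q_0}.
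\end{equation}

\emph{Step 3: proof of} (1). By \eqref{eq:span}, $\dim_{\kappa_i}\kappa_iS_{i,m_0}\leq Nq_0^n$. By \eqref{eq:expand}, $\dim_{\kappa_i}\kappa_iS_{i,m}$ is then bounded for each $m$. Choose a $p$-basis $\tau\subseteq W_i$ of $\kappa_i$. We have $\kappa_i=\sum_\alpha\kappa_i^q\tau^\alpha$, with exponents less than $q$, and $h_i^{nq}\tau^\alpha\in S_{i,nm_1q}$. It follows that the filtration $h_i^{-m}\kappa_iS_{i,(m_1+1)m}$ of $K_i/\kappa_i$ is $(n+c)$-stable. It contains $\kappa_iS_{i,m}$, and Lemma \ref{lem:model} applies to it.

\emph{Step 4: proof of} (2). Consider the Taylor expansion $\bL\otimes_k\kappa\to\bL[[s]]$, where $s=1\otimes\tau-\tau\otimes1$. Fix $j>0$, and let $J\subseteq\bL[[s]]$ be generated by the elements of $\bL\otimes W$ of order at least $j$. Let $\mathfrak P\supseteq J$ be a prime. Then $\bL\otimes W$ has finite-dimensional image modulo $\mathfrak P$. By going down, the preimage of $\mathfrak P$ in $\bL\otimes\kappa$ lifts to a prime of $\bL\otimes K$ contained in the kernel of multiplication. The contraction of this lift to $\sO$ is short, by \eqref{eq:span}. So it contains $\fp$, and \eqref{eq:constant} gives $\mathfrak P=(s)$.

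Thus finitely many $F_1,\dots,F_M\in\bL\otimes W$ of order at least $j$ generate an ideal containing some $(s)^{j'}$. The order condition is linear over $\kappa$, so we may take the $F_\mu$ in $\kappa\otimes W$. By Nakayama's lemma all this is a condition on finitely many Taylor coefficients. So it holds over $\kappa_i$ for almost all $i$.

For such $i$, the ring $\kappa_i\otimes_{\kappa_i^q}\kappa_i=\kappa_i[s]/(s_1^q,s_2^q,\dots)$ is spanned by the products $F^\beta s^\alpha$ with $|\alpha|<j'$. Those with $|\beta|>nq/j$ vanish. Hence $W_i^{\lfloor nq/j\rfloor+j'}$ spans $\kappa_i$ over $\kappa_i^q$, for every $q$. Take $j>n/\eps$.
\end{proof}

\begin{lemma}\label{lem:units}
Let $B_i$ be a bounded model with $d\geq1$. There are a projective model $Z$ of $K^\flat/\kappa^*$ and effective Cartier divisors $G_1,\dots,G_r$ on $Z$, with $H=G_1$ very ample, such that the following hold for almost all $i$. The divisor on $Z_i$ of every unit of $B_i$ is a rational combination of the $G_j$. The set of combinations that are numerically trivial on $Z_i$ does not depend on $i$.
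\end{lemma}

\begin{proof}
Let $B$ be the $\kappa^*$-algebra defined by the $B_i$, and let $Z_0$ be a projective closure of $\Spec B$. By \cite[Theorem 4.1]{dJ96} there is a regular projective alteration $Y\to Z_0$ on which the preimage of the boundary is a union of prime divisors $D_j$. These remain integral Cartier divisors on $Y_i$. So the divisor on $Y_i$ of a unit of $B_i$ is a combination of them. By flattening \cite{RG71} there is a projective birational $Z\to Z_0$ over which the strict transform of $Y$ is finite and flat. Take for the $G_j$ a very ample divisor and the norms of the pullbacks of the $D_j$. The first assertion follows by taking norms.

By the Hodge index theorem, a combination $D$ is numerically trivial if and only if $D\cdot H^{d-1}=0$ and, when $d\geq2$, $D\cdot G_j\cdot H^{d-2}=0$ for all $j$. These numbers do not depend on $i$.
\end{proof}

\section{Argument}\label{sec:argument}

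\begin{notation}
Let $(K,\lambda)$ be as in Theorem \ref{thm:fields}. Write $R_m=R_m(K,\lambda)$ and $R=\bigoplus_{m\geq0}R_m$. Let $t$ be the least integer for which $R_t$ is generically finite. For a form $\eta$ of weight $m$ put $a_\eta(E)=\ord_E\eta+m$.
\end{notation}

\begin{lemma}\label{lem:ring}
Let $c_0=l(2n+l+1)$.
\begin{enumerate}
\item If $l$ divides $m$, then $\Tr^e(R_{qm+1})\subseteq R_{m+1}$.
\item $R_m\neq0$ for all $m\gg0$. For each $f\in K$ there is a homogeneous $0\neq\theta\in R$ with $f\theta\in R$.
\item $R_m$ is birational for all $m\geq c_0t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An orthogonal $p$-basis at $E$ shows that $a_{\Tr^e\eta}(E)\geq a_\eta(E)/q$. This suffices if $\lambda(E)=0$. If $\lambda(E)=j/(lr)>0$, then $a_{\Tr^e\eta}(E)$ is an integer greater than $m\lambda(E)\in\frac1r\bZ$. So it is at least $m\lambda(E)+1/r\geq(m+1)\lambda(E)$.

(2) Choose $s_0,\dots,s_n\in R_t$ such that the $x_j=s_j/s_0$ form a transcendence basis. Put $\mu_E=\max(0,-\ord_Ex_1,\dots,-\ord_Ex_n)$. Then $a_{s_0}(E)\geq t\lambda(E)+\mu_E$. If $f$ is integral over $k[x]$, there is a $C$ with $\ord_Ef\geq-C\mu_E$ for all $E$, so $fs_0^C\in R$. Every element of $K$ is a quotient of two such functions, which proves the second assertion.

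Let $y$ be a $p$-basis integral over $k[x]$, and let $dy=dy_1\wedge\dots\wedge dy_n$. Then $a_{dy}(E)\geq1$ if $\mu_E=0$, and $a_{dy}(E)\geq\sum_j\ord_Ey_j$ always. So $a_{dy}(E)\geq1-C\mu_E$ for some $C$, and $s_0^C\,dy\in R_{Ct+1}$. Since $t$ and $Ct+1$ are coprime, the first assertion follows.

(3) Let $b_j$ be a basis of $K/k(x)$, and choose a homogeneous $0\neq\theta_0\in R$ with all $b_j\theta_0\in R$. Let $m>2nt$ be divisible by $l$. For $e\gg0$ there is a non-zero $\theta\in R_{qm+1}$ that is divisible in $R$ by $\theta_0s_0^{2nq}$. Then $x^\alpha b_j\theta\in R_{qm+1}$ for all $\alpha\in[0,2q)^n$. The traces $\eta$ of these forms with $\alpha\in[0,q)^n$ span $\omega_K^{\otimes(m+1)}$ over $k(x)$. By (1), both $\eta$ and all $x_j\eta$ lie in $R_{m+1}$. So $R_{m+1}$ is birational. Every integer $\geq c_0t$ is a sum of such numbers $m+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fields}]
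By Lemma \ref{lem:ring} it is enough to bound $t$. Suppose that there is a sequence $(K_i,\lambda_i)$ with $t_i\to\infty$. We mostly omit the index $i$. Statements are meant for almost all $i$, and \emph{fixed} means independent of $i$.

\emph{Step 1: a fibration with bounded fibers.} Choose $T\equiv1\pmod l$ with $c_0t<T\leq c_0t+l$. Choose non-zero $s\in R_T$, $\eta\in R_{T-1}$ and $\eta'\in R_{T+1}$. Put
\[
\omega=s/\eta,\qquad S_m=R_{mT}/s^m .
\]
Then $S_1$ generates $K$. If $l\mid m$ and $f\in S_{qm}$, then $f\omega(s^m\eta)^q\in R_{q(mT+T-1)+1}$. So Lemma \ref{lem:ring} gives $\Tr^e(f\omega)\in S_{m+1}\omega$. Hence $S$ is $l$-stable.

Apply Proposition \ref{prop:fibration} to get $\kappa$, $W$, $h$, $m_1$ and a bounded model $B$ of $K/\kappa$. Put $\sigma=(hs^{m_1})^l\in R_{lm_1T}$. Then $\sigma W\subseteq R$. So for each fixed $\eps>0$,
\begin{equation}\label{eq:absorb}
\sigma^{\lceil\eps q\rceil}\kappa\subseteq\kappa^qR\qquad(e\gg0).
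\end{equation}

We claim that $K/\kappa$ is not algebraic. Otherwise choose a homogeneous $0\neq\theta_0\in R$ that multiplies a basis of $K/\kappa$ into $R$. For a small fixed $\eps$ there is a multiple $m$ of $l$ with $\eps\,plm_1T<m<t-1$. For $e\gg0$, some non-zero element of $R_{qm+1}$ is divisible by $\theta_0\sigma^{\lceil\eps pq\rceil}$. By \eqref{eq:absorb}, $R_{qm+1}$ spans $\omega_K^{\otimes(qm+1)}$ over $K^{pq}$. Taking traces, $R_{m+1}$ spans $\omega_K^{\otimes(m+1)}$ over $K^p$. So its ratios contain a $p$-basis, and it is generically finite. This contradicts $m+1<t$.

Choose $f_1\in S_1$ transcendental over $\kappa$. Enlarge $B$ by inverting the bounded functions $f_1$ and $\eta\eta'/s^2$. The functions $s/\omega^T=\eta^T/s^{T-1}$ and $\eta'^{\,T}/s^{T+1}$ lie in $S\subseteq B$, and their product is $(\eta\eta'/s^2)^T$. So $s/\omega^T$ is a unit of $B$.

\emph{Step 2: a fixed polytope.} Take $Z$, $G_j$ and $H$ from Lemma \ref{lem:units}. We regard Cartier divisors as functions on valuations of $K/\kappa$. Each $u(G_j)$ is a fixed piecewise linear function of the values of $u$ on finitely many bounded functions. Consider the vectors formed by the $u(G_j)$, the values of $u$ on $h$, $f_1$ and the generators of $B$, and a rational number $a\geq a_\omega(u)$, where $u$ is a divisorial valuation of $K/\kappa$. By Theorem \ref{thm:polyhedral}, all of them are non-negative combinations of finitely many fixed such vectors. Say these come from $(u_1,a_1),\dots,(u_M,a_M)$.

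Let $N$ be the fixed real vector space of numerically trivial combinations of the $G_j$. A non-zero effective divisor on the normalization of $Z$ is not numerically trivial. So $\|D\|=\max_j(-u_j(D))$ is positive for $0\neq D\in N$. Put $\ell_v(D)=a_\omega(v)+v(D)$ and
\[
\sP=\{D\in N\mid\ell_u(D)\geq0\text{ for all divisorial }u\text{ of }K/\kappa\}=\{D\in N\mid a_j+u_j(D)\geq0\text{ for all }j\}.
\]
This is a fixed rational polytope. By Proposition \ref{prop:density}, $\ell_v\geq0$ on $\sP$ for every valuation $v$ of $K/\kappa$.

For $s'\in\{s,f_1s\}\subseteq R_T$, the divisor $D_{s'}=\frac1T\dv(s'/\omega^T)$ lies in $\sP$, since $\lambda\geq0$. These two points differ by $\frac1T\dv f_1\neq0$, so they have the same limit $D_\infty\in\sP$. Choose $s'$ with $D_{s'}\neq D_\infty$, and put $\Delta=(D_{s'}-D_\infty)/\|D_{s'}-D_\infty\|$. Let $\rho_0>0$ be fixed and smaller than every non-zero number $a_j+u_j(D_\infty)$. Then $D_\infty+\rho_0\Delta\in\sP$.

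Write $D_\infty$ as a convex combination of the vertices of $\sP$. If $v$ takes values in $\bZ$ and $a_\omega(v)<\infty$, then the values of $\ell_v$ at the vertices are non-negative and have a fixed denominator. So $\ell_v(D_\infty)$ lies in a fixed set that meets each bounded interval in finitely many points. Hence there is a fixed $\eps_1\in(0,1)$ such that, for all such $v$,
\begin{equation}\label{eq:gap}
\ell_v(D_\infty)\notin\Big(\beta,\frac{\beta}{1-\eps_1}\Big)\qquad\text{for every }\beta\in\tfrac1l\bZ\cap(0,2).
\end{equation}
Put $D=D_\infty+\eps_1\rho_0\Delta$. Then $D_{s'}$ lies in the open segment between $D_\infty$ and $D$, and every valuation $v$ of $K/\kappa$ satisfies
\begin{equation}\label{eq:convex}
\ell_v(D)\geq(1-\eps_1)\ell_v(D_\infty)\geq0 .
\end{equation}

\emph{Step 3: a valuation separating $D$ from the canonical ring.} Regard $U=\omega^l$ as a variable, and let
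\[
A=\bigoplus_{l\mid m}\kappa R_m\subseteq K[U],\qquad\Omega=\omega\wedge\dlog U .
\]
The fraction field of $A$ is $K(U)$. For $a\in KU^j$, the form $\omega\cdot\Tr^e(a\Omega)/\Omega$ is zero unless $q\mid j$, and then it is the pluricanonical trace $\Tr^e(a\omega)$. Since $\eta\omega=s$, Lemma \ref{lem:ring} and \eqref{eq:absorb} give
\[
U\cdot\big(\Tr^e(\eta\,\sigma^{\lceil\eps q\rceil}a\,\Omega)/\Omega\big)^l\in A\qquad(a\in A,\ e\gg0).
\]
So Theorem \ref{thm:shilov} applies with $\eta$, $\sigma$, $U$ in the roles of $h_0$, $h$, $\rho$, for any fixed $\eps>0$.

Let $u$ be one of the $u_j$ with $u(\Delta)=-1$. By the degree bound on $\kappa S_m$, there is a fixed $C$ such that $u\geq-Cm$ on $\kappa S_m$. Let $w_0$ be the Gauss extension of $u$ to $K(U)$ with $w_0(U)/l=C/T-u(D_s)$. Then $w_0(s^l)=lC$. If $a\in\kappa R_m$, then $a^T/s^m\in\kappa S_m$. So $w_0\geq0$ on $A$. Moreover $w_0(\sigma)$ is bounded, and $w_0(U)/l+u(D)$ tends to $-\eps_1\rho_0$. So there is a fixed rational $\eps>0$ with
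\begin{equation}\label{eq:negative}
w_0(U)/l+u(D)+2\eps\,w_0(\sigma)<0 .
\end{equation}

From now on we work with a single index $i$ for which all of the above holds. Choose a homogeneous $0\neq\theta\in A$ with $\theta H^0(Z,H)\subseteq A$. Let $\delta>0$ be small and rational. Choose a rational combination $D'\geq D$ of the $G_j$, close to $D$, such that $\delta H-D'$ is ample. For a sufficiently divisible $\nu$, take a section $g$ of $\nu(\delta H-D')$ that does not vanish at the center of $u$. Then $v(g)\geq\nu\,v(D'-\delta H)$ for all $v$, with equality for $v=u$. Put
\[
f=g\,U^{\nu/l}\,\theta^{\nu\delta}\,\sigma^{2\nu\eps}.
\]
By \eqref{eq:negative}, $w_0(f)<0$ if $\delta$ and $D'-D$ are small enough. This excludes case (1) of Theorem \ref{thm:shilov}. Let $\Sigma$ consist of $s'^{\,l}$, $\sigma$ and a basis of $\theta H^0(Z,H)$. We obtain a valuation $w$ as in case (2).

\emph{Step 4: the contradiction.} Let $v=w|_K$ and $\beta=a_\omega(v)-w(U)/l$. By \eqref{eq:restrict} and the choice of $w$,
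\begin{equation}\label{eq:beta}
\beta\leq\iota(w)+\eps\,w(\sigma).
\end{equation}
Since $w\geq0$ on $\Sigma$, we have $w(\sigma)\geq0$, $\ell_v(D_{s'})\geq\beta$ and $w(\theta)\geq v(H)$. The last inequality and $w(f)<0$ give $v(D)+w(U)/l+2\eps w(\sigma)<0$, that is,
\begin{equation}\label{eq:below}
\ell_v(D)+2\eps\,w(\sigma)<\beta .
\end{equation}
As $\ell_v(D)\geq0$, \eqref{eq:beta} and \eqref{eq:below} imply $0<\beta<2\iota(w)$. So $w$ is discrete, and we scale it to have value group $\bZ$. Then $a_\omega(v)$ is an integer, and $\beta\in\frac1l\bZ\cap(0,2)$.

We have $\ell_v(D)<\beta\leq\ell_v(D_{s'})$, and $D_{s'}$ lies strictly between $D_\infty$ and $D$. Hence $\ell_v(D_\infty)>\beta$. On the other hand, \eqref{eq:convex} and \eqref{eq:below} give $(1-\eps_1)\ell_v(D_\infty)<\beta$. This contradicts \eqref{eq:gap}.
\end{proof}

\section{Volumes and automorphisms}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:pairs} and Theorem \ref{thm:main}]
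Let $K$ be the function field of $X$. Put $\lambda(E)=1-\operatorname{coeff}_E\Delta$ if $E$ is a divisor on $X$, and $\lambda(E)=0$ otherwise. Since $(X,\Delta)$ is log canonical, the conditions at the exceptional divisors follow from those on $X$. So $R_m(K,\lambda)=H^0(X,\lfloor m(K_X+\Delta)\rfloor)$, and Theorem \ref{thm:fields} applies. A divisor that defines a birational map has volume at least one, which gives the bound on the volume. Theorem \ref{thm:main} is the case where $X$ is smooth, $\Delta=0$ and $l=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:aut}]
The birational image of $X$ under $|mK_X|$ has degree at most $\vol(mK_X)$, which gives the first assertion. For the second we argue as in \cite{HMX13}. Let $G$ be the group and $K=k(X)$. For a prime divisor $E$ of $K^G$, let $r_E$ be the ramification index of a prime divisor $E'$ of $K$ above it, and put $\lambda(E)=1/r_E$. The extension is tame, so $a_\eta(E')=r_Ea_\eta(E)$. Hence $R_j(K^G,\lambda)=H^0(X,jK_X)^G$ for all $j$. The canonical ring of $X$ is integral over its invariants, so $(K^G,\lambda)$ is of general type. By Theorem \ref{thm:fields}, the invariant part of $|mK_X|$ defines a generically finite map of degree $|G|$. Therefore $|G|\leq\vol(mK_X)$.
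\end{proof}

\appendix

\section{Log discrepancies of arbitrary valuations}\label{app}

We use the following standard fact \cite{BG84}. For finitely many elements of $K^\times$, the vectors of their values under the valuations of $K/\kappa$ form a finite union of rational polyhedral cones. The rational points of this set come from divisorial valuations, as one sees on the normalization of a toric compactification. The next statement adds control of the log discrepancy.

\begin{proposition}\label{prop:density}
Let $v$ be a valuation of $K/\kappa$ with $a_\omega(v)<\infty$, let $g_1,\dots,g_r\in K^\times$, and let $\delta>0$. There is a divisorial valuation $u$ of $K/\kappa$ with $|u(g_j)-v(g_j)|<\delta$ for all $j$ and $a_\omega(u)<a_\omega(v)+\delta$.
\end{proposition}

\begin{proof}
Let $\eps>0$. Choose a $p$-basis $x=(x_1,\dots,x_n)$ such that $b=\omega/\dlog x$ satisfies $v(b)>a_\omega(v)-\eps$.

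\emph{Step 1: $x$ is almost orthogonal.} Let $K_j=K^p(x_i\mid i\neq j)$. Replacing $x_j$ by $x_j-c$, with $c\in K_j$, does not change $dx_1\wedge\dots\wedge dx_n$. So $v(x_j-c)\leq v(x_j)+\eps$ for all $c\in K_j$, and hence for all $c$ in the completion $\widehat K_j$. The same holds if $c$ has degree less than $p$ over $\widehat K_j$. Indeed, $x_j$ is purely inseparable over $\widehat K_j$, so the conjugates of $c$ are equally close to $x_j$, and their mean, which lies in $\widehat K_j$, is at least as close.

Every $f\in K$ is a polynomial in $x_j$ of degree less than $p$ over $K_j$. Factoring it shows that $\xi_j=x_j\partial_j$ satisfies $v(\xi_jf)\geq v(f)-\eps$. The projection of $K$ onto $K^px^\alpha$ is $\prod_j(1-(\xi_j-\alpha_j)^{p-1})$, so it lowers $v$ by at most $n(p-1)\eps$. Iterating, each term of $f=\sum g_\alpha^qx^\alpha$ has value at least $v(f)-n(q-1)\eps$.

Let $\tau:K\to K[[s_1,\dots,s_n]]$ be the Taylor homomorphism with $x_j\mapsto x_j(1+s_j)$. For $q>|\beta|$, the coefficient of $s^\beta$ in $\tau f$ is $\sum_\alpha\binom\alpha\beta g_\alpha^qx^\alpha$. So it has value at least $v(f)-np\eps|\beta|$. Give each $s_j$ a rational weight $\rho\in(np\eps,2np\eps)$. Then every $\tau f$ converges for the Gauss valuation, and $v(\tau f-f)>v(f)$ for $f\neq0$.

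\emph{Step 2: reduction to finitely many inequalities.} Let $y$ be a primitive element of the separable extension $K/k(x)$ that is integral over $k[x]$, with minimal polynomial $\Phi(x,Y)$. Write $b$, the $g_j$ and a transcendence basis of $\kappa/k$ as quotients of finitely many polynomials $G(x,y)$. Let $y_M\in K[s]$ be the truncation of $\tau y$ in degree $M$, and expand
\[
\Phi\big(x(1+s),\,y_M+Y\big)=\sum_i\Phi_iY^i,\qquad\Phi_i\in K[s].
\]
As $M\to\infty$, $v(\Phi_0)$ tends to infinity, $v(\Phi_1)$ becomes constant, and all $v(\Phi_i)$ stay bounded below. Give $Y$ a large weight $\rho'$, and then take $M$ large. We get
\begin{equation}\label{eq:newton}
v(\Phi_iY^i)>v(\Phi_1Y)\quad(i\neq1),\qquad v\big(G(x(1+s),y_M+Y)-G(x,y)\big)>v(G(x,y))
\end{equation}
for each $G$. These are open conditions on the values of finitely many elements of $K$. So they also hold for a divisorial valuation $v'$ of $K/\kappa$ whose values on $b$ and the $g_j$ are within $\eps$ of those of $v$.

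\emph{Step 3: construction of $u$.} Let $w$ be the Gauss extension of $v'$ to $K(s)$ with $w(s_j)=\rho$. By \eqref{eq:newton} and Hensel's lemma, $\sum\Phi_iY^i$ has a root $Y_0$ of value greater than $\rho'$ in the completion of $K(s)$. So $x\mapsto x(1+s)$, $y\mapsto y_M+Y_0$ defines an embedding $\tau'$ of $K$ into this completion. Put $u=w\circ\tau'$. It is divisorial, because $w$ is divisorial on the finite extension $K(s,Y_0)$ of $K(s)$.

By \eqref{eq:newton}, $\tau'G$ and $G$ have the same initial form for $w$. So $u=v'$ on $b$ and on the $g_j$. Also, the chosen transcendence basis of $\kappa$ has value zero and algebraically independent residues for $u$, so $u$ is trivial on $\kappa$. Under $\tau'$, the derivation $\xi_j$ corresponds to $(1+s_j)\partial/\partial s_j$, which lowers $w$ by at most $\rho$. So $u(\dlog x'/\dlog x)\geq-n\rho$ for every $p$-basis $x'$, and
\[
a_\omega(u)\leq u(b)+n\rho\leq a_\omega(v)+\eps+2n^2p\,\eps .
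\]
Take $\eps$ small.
\end{proof}

\end{document}
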